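\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{hyperref}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\sloppy

\title[Rota's Basis Conjecture for several matroids]{A square-root bound for Rota's Basis Conjecture, for several matroids at once}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that, for every $n$, any $n$ disjoint bases of a rank-$n$ matroid have at least $n-\min\{2\sqrt{n\log n},\,10\sqrt n\}$ disjoint transversal bases. The same bound holds when each transversal is required to be a basis of its own matroid, provided that the $n$ given sets are bases of all of these matroids.
\end{abstract}
\maketitle

\section{Introduction}

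Let $B_1,\dots,B_n$ be disjoint bases of a rank-$n$ matroid. A basis that meets each $B_i$ in one element is called a \emph{transversal basis}. The following conjecture of Rota was published in~\cite{HR}.

\begin{conjecture}[Rota's Basis Conjecture]\label{conj}
The union of $n$ disjoint bases of a rank-$n$ matroid can be partitioned into $n$ transversal bases.
\end{conjecture}

This is known in special cases, such as real vector spaces of dimension $p\pm1$ for an odd prime $p$~\cite{Dr,Gl,HR}. For arbitrary matroids, Geelen and Webb~\cite{GW} found about $\sqrt n$ disjoint transversal bases, Dong and Geelen~\cite{DG} found $\frac{n}{7\log n}$, and Buci\'c, Kwan, Pokrovskiy, and Sudakov~\cite{BKPS} found $(\frac12-o(1))n$. Building on work of Pokrovskiy~\cite{Po}, Montgomery and Sauermann~\cite{MS} reached $(1-o(1))n$. We replace their error term by an explicit one of order $\sqrt n$, valid in every rank. Logarithms are natural, and we let
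\[
d=\left\lfloor\min\left\{2\sqrt{n\log n},\ 10\sqrt n\right\}\right\rfloor .
\]

\begin{theorem}\label{thm:main}
Any $n$ disjoint bases of a rank-$n$ matroid have at least $n-d$ disjoint transversal bases.
\end{theorem}

The bound exceeds $n/2$ as soon as $n\ge68$. It is the case $M_1=\dots=M_m$ of our main result, in which every transversal has its own matroid.

\begin{theorem}\label{thm:several}
Let $M_1,\dots,M_m$ be rank-$n$ matroids on a common ground set, and let $B_1,\dots,B_n$ be disjoint sets that are bases of each of them. If $m\le n-d$, then there are disjoint sets $T_1,\dots,T_m$ such that $T_j$ is a transversal basis of $M_j$ for each $j$.
\end{theorem}

We do not prove Conjecture~\ref{conj}, and no argument in the generality of Theorem~\ref{thm:several} can do so, since the conclusion of that theorem can fail whenever $m=n\ge2$. To see this, let $B_i=\{i\}\times\mathbb Z_n$, and call a set independent when its elements have distinct labels. In $M_1,\dots,M_{n-1}$ give $(i,x)$ the label $x$. In $M_n$ do the same, but add $1$ to the labels in $B_1$. If $T_1,\dots,T_n$ were disjoint, then each second coordinate would occur once in $T_n$. The labels of $T_n$ in $M_n$ would then have the wrong sum to be distinct.

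The rest of this introduction sets up the proof of Theorem~\ref{thm:several} and obtains the error term $2\sqrt{n\log n}$. The proof of one lemma, and the removal of the logarithm, are in Section~\ref{sec:details}. Several ingredients are familiar. As in~\cite{BKPS,MS,Po}, we exchange elements of the transversals with unused elements, and we do so along shortest cycles as in matroid intersection; see~\cite{Sch}. The way in which we set elements aside resembles Haxell's alternating trees~\cite{Ha}. Our double count is in the spirit of Conway's proof of the de Bruijn--Erd\H os Theorem; see~\cite[Chapter 19]{LW}.

The theorem is trivial when $n=1$, and also when $2\le n\le8$, since then $d\ge n$. So assume that $n\ge9$, which gives $d\ge8$. By repeating a matroid we may assume that $m=n-d\ge1$. Write $[n]=\{1,\dots,n\}$, and let $\cl_j$ denote closure in $M_j$.

A \emph{frame} is a sequence $\cT=(T_1,\dots,T_m)$ of sets, not necessarily disjoint, where $T_j$ is a transversal basis of $M_j$. Frames can be built greedily. We let $T_j(i)$ denote the element of $T_j\cap B_i$, and $T_j(A)=\{T_j(i):i\in A\}$. Let $U(\cT)$ be the set of elements of $B_1\cup\dots\cup B_n$ that lie in no $T_j$; it contains at least $d$ elements of each $B_i$. Choose a frame $\cT_0$ minimizing $|U(\cT_0)|$. From now on we suppose, for a contradiction, that two members of $\cT_0$ intersect.

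A \emph{position} consists of a frame $\cT$, a set $P\subseteq U(\cT)$ of \emph{reserved} elements, and sets $A_1,\dots,A_m\subseteq[n]$. The pair $(i,j)$ is \emph{active} if $i\in A_j$. A \emph{move} replaces one set $T_j$ by a transversal basis $T_j'$ of $M_j$ such that
\begin{itemize}
\item $T_j'\subseteq T_j\cup(U(\cT)-P)$,
\item $T_j'(i)=T_j(i)$ for all $i\notin A_j$, and
\item $\cl_j(T_j'(A_j))=\cl_j(T_j(A_j))$.
\end{itemize}
A move remains a move if we shrink $P$ or enlarge the sets $A_j$.

We start with $\cT=\cT_0$, $P=\emptyset$, and $A_1=\dots=A_m=[n]$, and we consider only those positions that arise from this one by the following two operations.
\begin{itemize}
\item \emph{Freezing.} If $(i,j)$ is active and no sequence of moves changes $T_j(i)$, then delete $i$ from $A_j$.
\item \emph{Reserving} an element $z\in B_i$. This is allowed only if $|P\cap B_i|\le d-2$. Make a sequence of moves, possibly empty, after which $z\in U(\cT)-P$. Then add $z$ to $P$, and delete $i$ from every $A_j$ for which $z\notin\cl_j(T_j(A_j))$.
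\end{itemize}
A position is \emph{settled} if no pair can be frozen. Any position can be made settled by repeated freezing.

A move cannot increase $|U(\cT)|$, and it would decrease $|U(\cT)|$ if it removed an element lying in two members of the frame. So, by the choice of $\cT_0$, such an element is never removed, and every element that is removed enters $U(\cT)$. In particular, each settled position has a pair that is not active.

The next lemma is the key to the argument; it is proved in Section~\ref{sec:details}.

\begin{lemma}\label{lem:nonempty}
In every position, each of $A_1,\dots,A_m$ is non-empty.
\end{lemma}

For a given position, let
\[
k_j=|A_j|,\quad g_i=|\{j:i\in A_j\}|,\quad h_i=|P\cap B_i|,\quad r_i=g_i+d-h_i .
\]
The numbers $k_j$ and $r_i$ lie between $1$ and $n$, and neither operation increases them.

\begin{lemma}\label{lem:reserve}
Consider a settled position, an index $i$ with $h_i\le d-2$, and non-negative weights $w_1,\dots,w_m$. We can reserve an element of $B_i$ so that the indices $j$ for which $i$ is deleted from $A_j$ have total weight at least
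\[
\sum_{j:\,i\in A_j}w_j\max\left\{0,\,1-\frac{k_j}{r_i}\right\}.
\]
\end{lemma}

\begin{proof}
Let $R$ consist of the elements of $B_i\cap(U(\cT)-P)$ together with the elements $T_j(i)$ for which $(i,j)$ is active. As the position is settled, each of the latter can be removed by a sequence of moves. So they are distinct, $|R|\ge r_i$, and any one element of $R$ can be reserved. The flat $\cl_j(T_j(A_j))$ is unaffected by moves, and it contains at most $k_j$ elements of $R$, because $R$ is independent in $M_j$. Hence a uniformly random element of $R$ achieves the bound in expectation.
\end{proof}

For an active pair $(i,j)$ let $e_{ij}=\frac1{k_j}-\frac1{r_i}$. We measure progress by
\[
\Psi=\sum_{i=1}^n\left(\frac1{r_i}-\frac1n\right).
\]
The terms of this sum are non-negative and never decrease. In a settled position some $r_i$ is less than $n$, so $\Psi>0$. By Lemma~\ref{lem:nonempty}, the sum of $e_{ij}$ over all active pairs is $m-\sum_i g_i/r_i$, and therefore
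\begin{equation}\label{eq:count}
\sum_{j=1}^m\sum_{i\in A_j}e_{ij}
=\sum_{i=1}^n\frac{d-h_i}{r_i}-d
=\sum_{i=1}^n(d-h_i)\left(\frac1{r_i}-\frac1n\right)-\frac{|P|}n .
\end{equation}

Consider a settled position in which every $h_i$ is at most $d-2$, and let $S\subseteq[n]$. To \emph{sweep $j$ avoiding $S$} is to do the following for as long as some $i\in A_j-S$ has $r_i>k_j$: reserve an element of $B_i$ that deletes $i$ from $A_j$, and then make the position settled. Lemma~\ref{lem:reserve} provides the element. A sweep reserves at most one element of each $B_i$. When $S$ is not mentioned, it is empty.

\begin{lemma}\label{lem:sweep}
Suppose that sweeping $j$ avoiding $S$ reduces $k_j$ from $k$ to $k'$. Then at most $k-k'$ elements are reserved, and $\Psi$ increases by at least
\[
\sum_{i\in A_j-S}e_{ij}+(k-k')\left(\frac1n-\frac{|S|}{kk'}\right),
\]
where $A_j$ and $e_{ij}$ refer to the position before the sweep.
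\end{lemma}

\begin{proof}
The first assertion is clear. Let $A$ and $A'$ be the values of $A_j$ before and after the sweep, let $L=A-A'$, and let $r_i$ denote the value before the sweep. For $i\in A'-S$, the value after the sweep is at most $k'$. So $\Psi$ increases by at least
\[
\sum_{i\in A'-S}\left(\frac1{k'}-\frac1{r_i}\right)
=\sum_{i\in A-S}e_{ij}+\sum_{i\in L-S}\frac1{r_i}+\frac{|A'-S|}{k'}-\frac{|A-S|}{k}.
\]
Moreover
\[
\frac{|A'-S|}{k'}-\frac{|A-S|}{k}
=\frac{|A\cap S|}{k}-\frac{|A'\cap S|}{k'}
=\frac{|L\cap S|}{k}-\frac{|A'\cap S|\,|L|}{kk'}.
\]
The result follows since $r_i\le n$, $k\le n$, and $|L|=k-k'$.
\end{proof}

These lemmas already give the first of our two bounds.

\begin{proof}[Proof of Theorem~\ref{thm:several} when $d=\lfloor2\sqrt{n\log n}\rfloor$]
Make the starting position settled. We will perform $d-1$ sweeps; this is possible because $h_i\le t-1\le d-2$ before the $t$-th one. Let $\Theta=\Psi-|P|/n$. By Lemma~\ref{lem:sweep}, sweeping $j$ increases $\Theta$ by at least $\sum_{i\in A_j}e_{ij}$.

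First sweep an index $j$ with $k_j<n$. Before this sweep $\Theta=\Psi$ and
\[
\sum_{i\in A_j}e_{ij}=1-\sum_{i\in A_j}\frac1{r_i}\ge1-\frac{k_j}n-\Psi\ge\frac1n-\Psi ,
\]
so afterwards $\Theta\ge1/n$. Before the $t$-th sweep, where $2\le t\le d-1$, the right side of~\eqref{eq:count} is at least $(d-t+1)\Theta$. We can therefore choose $j$ so that this sweep multiplies $\Theta$ by at least $1+(d-t+1)/m$.

We always have $\Theta<n$. Using $\log(1+x)\ge\frac{2x}{2+x}$ for $x\ge0$, we get
\[
2\log n>\sum_{a=2}^{d-1}\log\left(1+\frac am\right)\ge\sum_{a=2}^{d-1}\frac{2a}{2n-d}=\frac{d^2-d-2}{2n-d}.
\]
Thus $d^2-d-2+2d\log n<4n\log n<(d+1)^2$, and so $d(2\log n-3)<3$. This is false, as $n\ge9$ and $d\ge8$.
\end{proof}

\section{Technical details}\label{sec:details}

We first supply the proof that was postponed.

\begin{proof}[Proof of Lemma~\ref{lem:nonempty}]
Suppose that we have reached a position, with frame $\cT$ and reserved set $P$, in which $A_j=\emptyset$. An operation deletes at most one index from $A_j$, so we may assume that the indices were deleted in the order $1,\dots,n$. Let $x_i=T_j(i)$ and $F_i=\cl_j(\{x_i,\dots,x_n\})$. Immediately before $i$ was deleted we had $A_j=\{i,\dots,n\}$, and all subsequent moves preserved $\cl_j(T_j(\{i,\dots,n\}))$. So this flat was equal to $F_i$ at that time.

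We choose $y_i\in B_i\cap U(\cT)$ for each $i$ as follows. If $i$ was deleted from $A_j$ by reserving an element, then $y_i$ is that element; in this case $y_i\notin F_i$. If $(i,j)$ was frozen, then $y_i$ is any element of $B_i\cap(U(\cT)-P)$; one exists because $|P\cap B_i|<d$.

Form a directed graph on $[n]$, possibly with loops, that has an arc from $i$ to $i'$ when $x_{i'}$ lies in the unique circuit of $M_j$ contained in $T_j\cup\{y_i\}$. Since $y_i$ is not a loop of $M_j$, every vertex has an outgoing arc. Let $K$ be a strongly connected component with no arc leaving it, and let $c$ be its least vertex. For each $i\in K$ we have
\[
y_i\in\cl_j(\{x_{i'}:i'\in K\})\subseteq F_c .
\]
In particular $y_c\in F_c$, so $(c,j)$ was frozen.

Let $c=i_0,i_1,\dots,i_q=c$, where $q\ge1$, be a shortest directed cycle through $c$. It lies in $K$. Let
\[
T_j'=\left(T_j-\{x_{i_1},\dots,x_{i_q}\}\right)\cup\{y_{i_0},\dots,y_{i_{q-1}}\},
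\]
which meets each $B_i$ in one element. For $0\le a<q$, the circuit in $T_j\cup\{y_{i_a}\}$ contains $x_{i_{a+1}}$ and, by the minimality of $q$, contains no $x_{i_b}$ with $a+1<b\le q$. So $T_j'$ spans $x_{i_1},\dots,x_{i_q}$ in turn, and hence is a transversal basis of $M_j$. It agrees with $T_j$ on $B_1,\dots,B_{c-1}$. The set $T_j'(\{c,\dots,n\})$ is independent, lies in $F_c$, and has size equal to the rank of $F_c$, so it spans $F_c$. Finally, none of the elements $y_i$ with $i\in K$ had been reserved when $(c,j)$ was frozen.

Now return to the position immediately before $(c,j)$ was frozen. All of the moves made since then are permitted with the reserved set and the active pairs of that position. We have just shown that they may be followed by the replacement of $T_j$ with $T_j'$. This sequence of moves changes $T_j(c)$, so $(c,j)$ could not have been frozen.
\end{proof}

Two things are needed to remove the logarithm. While $\Psi$ is small we will avoid the bases $B_i$ that have supplied many reserved elements. Once $\Psi$ is large we will stop sweeping, and instead reserve elements that make many pairs inactive at once. In the second stage we spread the reservations by means of exponential weights, as in online load balancing~\cite{AAFPW}.

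\begin{proof}[Proof of Theorem~\ref{thm:several} in the remaining case]
Let $s=\sqrt n$. We may assume that $10s<2\sqrt{n\log n}$, so that $d=\lfloor10s\rfloor$, $n>e^{25}$, and $s>10^5$.

\begin{claim}
There is a settled position in which $\Psi\ge\frac12$, $|P|\le3n$, and $h_i\le\frac s3+2$ for all $i$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\tau=\lceil s/3\rceil$. After making the starting position settled, we have
\begin{equation}\label{eq:inv}
|P|\le2n\Psi\quad\text{and}\quad h_i\le\tau\ \text{ for all }i.
\end{equation}
Consider any settled position satisfying~\eqref{eq:inv} in which $\Psi<\frac12$ and every $k_j$ exceeds $n/2$. Let $S=\{i:h_i=\tau\}$. As $|P|\le n$, we have $|S|\le3s$. For each $i'\in S$,
\begin{align*}
\sum_{j:\,i'\in A_j}e_{i'j}
&\le\sum_{j=1}^m\left(\frac1{k_j}-\frac1n\right)
\le\frac2{n^2}\sum_{j=1}^m(n-k_j)\\
&=\frac2{n^2}\sum_{i=1}^n(m-g_i)
\le\frac2{n^2}\sum_{i=1}^n(n-r_i)\le2\Psi .
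\end{align*}
So the indices in $S$ contribute at most $6s\Psi$ to the left side of~\eqref{eq:count}, whereas the right side is at least $(d-\tau-2)\Psi>6s\Psi$. Hence $\sum_{i\in A_j-S}e_{ij}>0$ for some $j$.

Sweep $j$ avoiding $S$, and suppose that $k_j$ falls from $k$ to $k'$. At least one element is reserved, and every $h_i$ remains at most $\tau$. If $k'>n/2$, then, by Lemma~\ref{lem:sweep}, $|P|$ increases by at most $k-k'$ and $\Psi$ increases by at least
\[
(k-k')\left(\frac1n-\frac{12s}{n^2}\right)\ge\frac{k-k'}{2n},
\]
so~\eqref{eq:inv} is preserved.

Repeating this, we arrive at a settled position in which $|P|\le2n$, every $h_i$ is at most $\tau$, and either $\Psi\ge\frac12$ or $k_j\le n/2$ for some $j$. In the first case we are done. In the second case sweep $j$, avoiding nothing. Afterwards $r_i\le k_j$ for all $i\in A_j$, so $\Psi\ge k_j\big(\frac1{k_j}-\frac1n\big)\ge\frac12$.
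\end{proof}

We continue from the position given by the claim, reserving one element at a time and making the position settled after each reservation. Let $t_i$ be the number of further elements reserved from $B_i$, and let
\[
V=\sum_{i=1}^n2^{t_i}\quad\text{and}\quad G=(k_1\cdots k_m)^{1/m}.
\]
At first $V=n$ and $G\le n$, so
\begin{equation}\label{eq:pot}
\log V+\frac{G}{1.1s}\le\log n+\frac{s}{1.1}.
\end{equation}
We will show that, whenever~\eqref{eq:pot} holds, we can reserve another element and preserve it. This is a contradiction, as there are only finitely many elements.

By~\eqref{eq:pot}, each $t_i$ is at most $(\log n+s/1.1)/\log2\le1.4s$. Therefore
\[
d-h_i\ge(10s-1)-\left(\frac s3+2\right)-1.4s\ge8s
\]
for all $i$. It follows that $k_j\ge8s$ for all $j$. Indeed, otherwise every index $i$ remaining in $A_j$ during a sweep of $j$ would satisfy $r_i\ge8s>k_j$. That sweep would empty $A_j$, contrary to Lemma~\ref{lem:nonempty}.

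Let $X_i=\sum_{j:\,i\in A_j}\max\{0,e_{ij}\}$ and $X=X_1+\dots+X_n$. The two expressions in~\eqref{eq:count} give
\[
X\ge8s\sum_{i=1}^n\frac1{r_i}-d
\quad\text{and}\quad
X\ge8s\Psi-\frac{|P|}n\ge4s-3-1.4s\ge\frac d4 .
\]
For each active pair $(i,j)$,
\[
\frac1{k_j^2}-\frac1{r_i^2}\le\frac2{k_j}\max\{0,e_{ij}\}\le\frac{\max\{0,e_{ij}\}}{4s}.
\]
Sum this over the active pairs, recalling that $g_i\le r_i$. Together with the inequality of arithmetic and geometric means, this yields
\begin{equation}\label{eq:G}
\frac{8sm}G\le8s\sum_{j=1}^m\frac1{k_j}\le8s\sum_{i=1}^n\frac1{r_i}+2X\le3X+d\le7X .
\end{equation}

Choose $i$ with $X_i/X\ge2^{t_i}/V$. Reserve an element of $B_i$ using Lemma~\ref{lem:reserve} with weights $w_j=1/k_j$, and make the position settled. This adds $2^{t_i}$ to $V$, so $\log V$ increases by at most $X_i/X$.

The sum of $1/k_j$ over those $j$ for which $A_j$ loses $i$ is at least $X_i$. So $\log G$ decreases by at least $x=X_i/m$, and $x\le1/(8s)$. By~\eqref{eq:G}, $G$ decreases by at least
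\[
G(1-e^{-x})\ge0.99\,Gx\ge0.99\cdot\frac{8s}7\cdot\frac{X_i}X\ge1.1s\,\frac{X_i}X .
\]
Hence the left side of~\eqref{eq:pot} does not increase. This proves Theorem~\ref{thm:several}, and with it Theorem~\ref{thm:main}.
\end{proof}

\end{document}
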